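\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\N{{\mathbb{N}}}
\def\Z{{\mathbb{Z}}}
\def\R{{\mathbb{R}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}

\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Universality for groups acting freely on $\Lambda$-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Groups with well-behaved length functions in an ordered abelian group $\Lambda$ are known to have hierarchies. We show that there is no effective way to tell which hierarchies occur. Every effectively closed compact subset of $(0,\infty)^k$ is the set of translation length ratios of the free actions, on all $\Lambda$-trees, of some hyperbolic HNN extension of a free group. Consequently, the finitely presented tree-free groups cannot be recursively enumerated, the universal theory of tree-free groups is undecidable, and some hyperbolic tree-free group has no computable free length function.
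\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Abstract length functions on groups go back to Lyndon \cite{Ly}. Through the work of Chiswell, Morgan and Shalen \cite{MS}, and Alperin and Bass \cite{AB} they became the theory of actions on $\Lambda$-trees. The main problem of that theory is to describe the finitely generated, or finitely presented, {\em tree-free} groups. These are the groups which act freely and without inversions on a $\Lambda$-tree for some ordered abelian group $\Lambda$.

For $\Lambda = \R$, Rips' theorem gives an explicit list (see \cite{GLP}). In the non-Archimedean case the known results produce a hierarchy of splittings over abelian subgroups. This was done for $\Z^n$ in \cite{Bass, KMRS}, for $\R^n$ in \cite{Gu}, and for finitely presented groups and arbitrary $\Lambda$ in \cite{KMS}. The program was extended to hyperbolic $\Lambda$-metric spaces in \cite{GKMS}, and Grecianu, Myasnikov and Serbin \cite{GMS} obtained a hierarchy for groups with proper regular hyperbolic length functions in $\Z^n$.

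A description of the groups also needs the converse: which hierarchies come from actions? For $\Z^n$-trees there is such a converse \cite{KMRS, KMS}, in which associated subgroups are required to have equal lengths. In this paper we determine what such conditions can express when $\Lambda$ is arbitrary. Already for a hierarchy with one step over a free group, they can express every effectively closed condition on a compact set of length ratios.

\smallskip

The statement requires a few definitions (see also Section \ref{sec:prelim}). For $a, b \in \Lambda$ with $b > 0$, the {\em ratio} of $a$ to $b$ is
$$(a : b) = \sup\{r \in \Q \mid r b \leqslant a\} \in \R \cup \{\pm\infty\}.$$
Write $\|g\|$ for the translation length of $g$. Given a free action and elements $g_0, \ldots, g_k$ with $g_0 \neq 1$, their {\em ratio vector} has the coordinates $(\|g_i\| : \|g_0\|)$, where $i \in [1,k]$. A set $P \subseteq \R^k$ is {\em effectively closed} if its complement is the union of a recursively enumerable family of open boxes with rational vertices. We give $\R^2$ the right lexicographic order.

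\smallskip

{\bf Theorem \ref{th:main}.} {\em Let $P \subset (0,\infty)^k$ be compact and effectively closed. There are a finitely generated free group $F$, a word-hyperbolic HNN extension
$$G = \langle F, t_1, \ldots, t_n \mid t_i v_i t_i^{-1} = u_i,\ i \in [1,n] \rangle,$$
and non-trivial elements $g_0, \ldots, g_k \in F$ with the following properties.
\begin{enumerate}
\item[(a)] If $\phi$ is a homomorphism from $G$ to a group acting freely on a $\Lambda$-tree and $\phi(g_0) \neq 1$, then the ratio vector of $\phi(g_0), \ldots, \phi(g_k)$ lies in $P$.
\item[(b)] Every point of $P$ is the ratio vector of $g_0, \ldots, g_k$ for a free action of $G$ on an $\R^2$-tree.
\end{enumerate}
The presentation and the elements can be computed from a rational box containing $P$ and an algorithm enumerating the complement of $P$.

Conversely, for any finitely presented group and any non-trivial elements $g_0, \ldots, g_k$ of it, the finite ratio vectors of its free actions form an effectively closed set.}

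\smallskip

Three consequences are derived at the end of the paper.
\begin{enumerate}
\item No algorithm lists the finitely presented tree-free groups up to isomorphism. Such lists exist for $\R$-free groups, by Rips' theorem, and for limit groups \cite{GW}. So the Alperin--Bass problem has no solution of this kind.
\item The universal theory of tree-free groups is undecidable. Kharlampovich, Myasnikov and Remeslennikov asked about the elementary theory of this class \cite[Problem (GA4)]{BMS}; undecidability appears already for quasi-identities.
\item There is a hyperbolic tree-free group such that the relation $\|g\| \leqslant \|h\|$ is undecidable for every one of its free actions.
\end{enumerate}

The proof turns equalities of translation lengths into linear equations on a Lyndon length function. Such equations can describe a segment with three periods and force its proportions to be cubic irrationals. They can then confine a point of this segment to a Cantor set. The Cantor set yields multiplication of real numbers, and multiplication allows us to run computations on its digits.

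Several ingredients come from earlier work. The three-period system and its Euclidean algorithm are those of Arnoux--Rauzy words and the Rauzy gasket \cite{AR, Le, CMR, AS}, and the expansions we use are the tribonacci expansions of \cite{Ra}. The trees are built as in \cite{GL} and \cite{Bass}. The masking of digits follows proofs of the unsolvability of Hilbert's tenth problem such as \cite{JM}. Carries are handled by a dominant-coefficient identity as in \cite{FPS} and by Garsia's norm argument \cite{Ga}.

The closest recent result is the undecidability of word equations with length constraints \cite{Gam, WELC}; the second of these papers also uses a ternary Euclidean algorithm. We do not use that result. It concerns finite words, for which solvability is recursively enumerable, whereas here it is unsolvability that is recursively enumerable.

\section{Preliminaries}
\label{sec:prelim}

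The facts on $\Lambda$-trees quoted below can be found in \cite[Chapters 2, 3 and 5]{Ch}.

\subsection{$\Lambda$-trees and length functions}

Free actions are always assumed to be without inversions. Extending scalars, we may assume that $\Lambda$ is divisible. For fixed $b > 0$, the map $a \mapsto (a:b)$ is $\Q$-linear and non-decreasing where it is finite. Also $(a:b)(b:b') = (a:b')$ when both factors are finite.

For $l : G \to \Lambda$ put $c(g,h) = \frac12(l(g) + l(h) - l(g^{-1}h))$. The function $l$ has the form $l(g) = d(o, go)$ for an action on a $\Lambda$-tree with base point $o$ if and only if
$$l(1) = 0, \qquad l(g) = l(g^{-1}), \qquad c(f,g) \geqslant \min\{c(f,h), c(g,h)\}$$
for all $f, g, h$. An element $g$ is hyperbolic if and only if $l(g^2) > l(g)$. We call $l$ {\em free} if this holds for all $g \neq 1$, that is, if the action is free. In that case $\|g\| = l(g^2) - l(g)$. Each $g \neq 1$ then has an axis $A_g$, which is a closed subtree, and $l(g^m) = |m|\,\|g\| + 2d(o, A_g)$ for $m \neq 0$.

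Let the action be free. We write $g \preceq h$ if $go \in [o, ho]$, that is, if $l(h) = l(g) + l(g^{-1}h)$. Two non-degenerate segments issuing from the same point have the same {\em germ} if they share a non-degenerate initial segment. For $g \neq 1$ let $\tau(g)$ be the germ of $[o, go]$ at $o$. Thus $\tau(g) = \tau(h)$ means $c(g,h) > 0$. For non-trivial $h_1, \ldots, h_m$, with indices taken modulo $m$,
\begin{equation}
\label{eq:reduced}
\|h_1 \cdots h_m\| = \sum l(h_i) \quad \Longleftrightarrow \quad \tau(h_i^{-1}) \neq \tau(h_{i+1}) \ \text{ for all } i.
\end{equation}
Indeed, a concatenation of segments without backtracking is a segment. If there is backtracking, then some cyclic permutation of the product, or of its square, is shortened.

\subsection{The case $\Lambda = \R$}

We use three constructions. First, free real length functions on two groups extend to a free real length function on their free product, by adding the lengths of the syllables. The second construction is the tree associated with a system of isometries.

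\begin{lemma}[{\cite[Section I]{GL}}]
\label{le:GL}
Let $K \subset \R$ be a compact interval and $X$ a finite set. To each $s \in X$ assign a translation between two non-empty closed subintervals of $K$, possibly points. Then $F(X)$ acts on an $\R$-tree containing $K$ so that every orbit meets $K$ and the following holds. For $t, t' \in K$ and a reduced word $g$, we have $gt = t'$ if and only if the corresponding composition of partial translations is defined at $t$ and sends it to $t'$.
\end{lemma}

In particular, this action is free if there are no cycles in the graph with vertex set $K$ that has an edge from $t$ to $st$ whenever $s \in X$ is defined at $t$.

The third construction is a special case of one due to Bass \cite{Bass}. We include a proof.

\begin{lemma}
\label{le:HNN}
Let $u_1, v_1, \ldots, u_n, v_n$ be non-trivial elements of a finitely generated free group $F$. Suppose that none is a proper power and that none is conjugate to another one or to its inverse. Then $G = \langle F, t_1, \ldots, t_n \mid t_i v_i t_i^{-1} = u_i \rangle$ is word-hyperbolic. Moreover, every free real length function $l$ on $F$ with $\|u_i\| = \|v_i\|$ for all $i$ extends to a free length function $G \to \R^2$, equal to $(l,0)$ on $F$.
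\end{lemma}
\begin{proof}
Let $S$ be the Bass--Serre tree. Generators of the stabilizers of two distinct edges at a vertex of $S$ do not commute. So the splitting is acylindrical, with quasiconvex edge groups, and $G$ is hyperbolic by \cite{BF}.

Let $T$ be an $\R$-tree defining $l$. The $G$-set $G \times_F T$ consists of one copy $T_v$ of $T$ for each vertex $v$ of $S$. For each oriented edge $e$ choose a generator $c_e$ of its stabilizer, equivariantly and with $c_{\bar e} = c_e^{-1}$. Let $\varepsilon_e$ be the attracting end of $c_e$ in the tree at the origin of $e$. Distinct edges with the same origin give distinct ends. Otherwise the commutator of the two generators would fix a point far out on a common ray of their axes.

Let $h_e$ be a Busemann function, decreasing with unit speed towards $\varepsilon_e$. Since $\|u_i\| = \|v_i\|$, the sum $h_e(x) + h_{\bar e}(y)$ is $c_e$-invariant. We may therefore choose the functions so that the family of these sums is $G$-invariant. For distinct $e, f$ with the same origin, let $\Delta(e,f)$ be the constant value of $h_e + h_f$ on the line from $\varepsilon_e$ to $\varepsilon_f$. Give each $T_v$ the metric $(d,0)$. If $x \in T_v$, $y \in T_{v'}$ and $e_1 \cdots e_m$ is the geodesic from $v$ to $v' \neq v$, put
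$$d(x,y) = \Big( h_{e_1}(x) + \sum_{i=1}^{m-1} \Delta(\bar e_i, e_{i+1}) + h_{\bar e_m}(y),\ m \Big).$$
This function is $G$-invariant.

Fix finitely many points and a finite subtree of $S$ over which they lie. For each oriented edge $e$ of the subtree fix a ray to $\varepsilon_e$, and take its point with $h_e = -R/2$, where $R$ is large. Identifying the points taken for $e$ and $\bar e$ produces an $\R$-tree. In it, two of the fixed points with $d(x,y) = (r,m)$ are at distance $r + mR$. Since this holds for all large $R$, the function $d$ is a $0$-hyperbolic $\R^2$-metric.

Hence $g \mapsto d(o, go)$ comes from an action on an $\R^2$-tree. Elements hyperbolic in $S$ are hyperbolic in this tree, by the second coordinate. Every other non-trivial element is conjugate into $F$, and so it is hyperbolic as well.
\end{proof}

\section{The length ratios of groups acting freely on $\Lambda$-trees}
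\label{sec:ratios}

\subsection{Length systems}

A {\em form} over a finite alphabet $X$ is a finite rational linear combination of symbols $l(g)$, where $g \in F(X)$. A {\em length system} consists of finitely many equations between forms, together with a {\em unit} form $\lambda_0$ and {\em output} forms $\lambda_1, \ldots, \lambda_k$. Conditions such as $g \preceq h$ and $c(g,h) = 0$ are equations of this kind.

A {\em solution} is a homomorphism from $F(X)$ to a group with a free length function, in any $\Lambda$, for which the equations hold and $\lambda_0 > 0$. Its {\em value} is the vector with coordinates $(\lambda_i : \lambda_0)$. A solution is {\em real} if it is given by a free real length function on $F(X)$ itself. A system {\em represents} a compact set $P \subset \R^k$ if the value of every solution lies in $P$ and every point of $P$ is the value of a real solution.

\begin{lemma}
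\label{le:closure}
Closed rational intervals are representable. The representable sets are closed under products, intersections with rational hyperplanes, images under rational affine maps, intersections, and the operation
$$P \mapsto \{(s, sp) \mid s \in [1,3],\ p \in P\}.$$
\end{lemma}
\begin{proof}
The system with no equations, unit $l(x)$ and output $c(x,y)$ represents $[0,1]$. To realize the value $t$, take $x = uv$ and $y = uv'$ in a free group whose generators $u, v, v'$ have lengths $t, 1-t, 1$, omitting a generator of length $0$. For a hyperplane we add an equation, and for an affine image we change the outputs.

Real solutions of systems on disjoint alphabets can be rescaled independently and combined by a free product. So, for a product of sets, take the union of two systems and equate their units. Intersections now follow from the preceding operations. For the last operation, equate the unit $\lambda_0$ of the system for $P$ with the output of a system for $[1,3]$. Use the unit of the latter and the outputs $\lambda_0, \ldots, \lambda_k$.
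\end{proof}

We may thus use conjunctions and existential quantifiers freely when describing representable sets.

\subsection{A segment with three periods}

Let $\beta = 1.8392\ldots$ be the real root of $\beta^3 = \beta^2 + \beta + 1$. The other roots $\omega, \bar\omega$ have modulus $\beta^{-1/2}$. Put
$$\alpha = \beta^{-1} = 0.5436\ldots, \qquad q = \alpha^3 = 0.1607\ldots, \qquad \theta = q^3 = 1/240.90\ldots,$$
$$D = \Big\{ \sum_{n \geqslant 0} e_n \theta^n \ \Big|\ e_n \in \{0,1\} \Big\}.$$
In this subsection we represent $D$ and the multiplication of real numbers.

Take the alphabet $\{x_0, p_1, p_2, p_3, y_1, y_2\}$ and put $x_i = p_i^{-1} x_0$ for $i = 1,2,3$. Denote the form $l(x_i)$ by $w_i$ and the form $l(x_1^{-1} y_1)$ by $z$. Let $\Theta$ consist of the equations
\begin{gather*}
p_i \preceq x_0, \qquad x_i \preceq x_0, \qquad c(x_i^{-1} x_0, x_j^{-1} x_0) = 0 \qquad (i, j \in \{1,2,3\},\ i \neq j),\\
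w_0 = w_1 + w_2 + w_3, \qquad x_1 \preceq y_1 \preceq x_0, \qquad x_2 \preceq y_2 \preceq x_0,\\
l(x_2^{-1} y_2) = z, \qquad c(y_1^{-1} x_0, y_2^{-1} x_0) = 0.
\end{gather*}

Let $(w_1, w_2, w_3)$ be any triple of positive elements of $\Lambda$, with sum $w_0$. A {\em coloring} of this triple is a function $W$ on $[0, w_0) \subset \Lambda$ such that $W(w_1), W(w_2), W(w_3)$ are pairwise distinct and
$$W(t) = W(t + w_0 - w_i) \qquad (0 \leqslant t < w_i,\ i = 1,2,3).$$

\begin{lemma}
\label{le:coloring}
\begin{enumerate}
\item Suppose that $\Theta$ holds in a group acting freely on a $\Lambda$-tree, and that $w_1, w_2, w_3 > 0$. Then this triple has a coloring $W$ such that $W(w_1 + z) \neq W(w_2 + z)$ if $z < w_3$.
\item If $W$ is a coloring of a triple with $w_1 > w_2, w_3$, then $w_4 = w_1 - w_2 - w_3$ is positive, and $W$ restricts to a coloring of $(w_2, w_3, w_4)$.
\end{enumerate}
\end{lemma}
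\begin{proof}
(1) Identify $[o, x_0 o]$ with $[0, w_0]$. Let $W(t)$ be the orbit of the germ of $[t, w_0]$ at $t$. The element $p_i$ translates $[0, w_i]$ onto $[w_0 - w_i, w_0]$, which gives the three periods.

Suppose that $fo, ho \in [0, w_0)$ have the same color. By freeness, the element matching their germs is $hf^{-1}$, and therefore $c(f^{-1}x_0, h^{-1}x_0) > 0$. The system excludes this for the pairs $x_i, x_j$ and $y_1, y_2$.

(2) For $i = 2,3$ and $0 \leqslant t < w_i$ we have
$$W(t + w_1 - w_i) = W(t + w_0 - w_i) = W(t).$$
If $w_4 \leqslant 0$, this applies to $t = -w_4$ for both values of $i$, and gives $W(w_3) = W(w_2)$. So $w_4 > 0$. The displayed equalities give two of the required periods. The third is $w_1 - w_4 = w_0 - w_1$, and $W(w_4) = W(w_1)$.
\end{proof}

Let $M(v_1, v_2, v_3) = (v_1 + v_2 + v_3, v_1, v_2)$. This matrix lies in $GL_3(\Z)$ and has the eigenvalues $\beta, \omega, \bar\omega$. The vector $\xi = (\alpha, \alpha^2, \alpha^3)$ is an eigenvector for $\beta$. Let $\mathcal H \subset \R^3$ be the open cone of positive vectors with $v_2, v_3 < v_1 < v_2 + v_3$. By Lemma \ref{le:coloring}(2), if a triple $\mathbf v \in \Lambda^3$ satisfies these strict inequalities, then no $M^n \mathbf v$ with $n \geqslant 0$ has a coloring.

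\begin{lemma}
\label{le:cover}
There are integer polynomials $Q_1, \ldots, Q_m$ with $Q_j(\beta) > 0$ and the following property. For every non-negative $\mathbf v \in \R^3$ which is not a multiple of $\xi$, there are $j$ and $n \geqslant 0$ with $Q_j(M)\mathbf v \in M^n \mathcal H$.
\end{lemma}
\begin{proof}
Choose non-zero linear maps $f : \R^3 \to \R$ and $g : \R^3 \to \C$ with $fM = \beta f$ and $gM = \omega g$, where $f$ has positive coefficients. The function $\zeta = g/f$ identifies the rays in $\{f > 0\}$ with $\C$. The ray of $\xi$ corresponds to $0$, the non-negative cone lies in a disc $|\zeta| \leqslant R$, and $\mathcal H$ corresponds to a non-empty open set $U$.

If $Q(\beta) > 0$, then $Q(M)$ acts on $\C$ as multiplication by $Q(\omega)/Q(\beta)$. These multipliers are dense in $\C$, since $\Q(\beta)$ is dense in $\R \times \C$. Put $\mu = \omega/\beta$. By compactness there are $Q_1, \ldots, Q_m$ such that each point of the annulus $|\mu| R \leqslant |\zeta| \leqslant R$ is moved into $U$ by one of their multipliers. Every non-zero point of the disc is $\mu^n$ times a point of the annulus, with $n \geqslant 0$, and so it is moved into $\mu^n U$.
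\end{proof}

Fix these polynomials once and for all. Let $\Theta'$ consist of $\Theta$ and $m$ further copies of $\Theta$ on disjoint alphabets, with the equations
$$(w_1^{(j)}, w_2^{(j)}, w_3^{(j)}) = Q_j(M)(w_1, w_2, w_3).$$
Its unit is $w_3$. Let $J = [1 - \alpha, \alpha]$, and let $C$ be the largest subset of $[0,1]$ satisfying
\begin{equation}
\label{eq:C}
C \subseteq qC \ \cup\ J \ \cup\ (1 - q + qC).
\end{equation}
It exists because this condition is preserved under unions.

\begin{lemma}
\label{le:sound}
In every solution of $\Theta'$ we have $(w_2 : w_3) = \beta$ and $(w_1 : w_3) = \beta^2$. If $z < w_3$, then $(z : w_3) \in C$.
\end{lemma}
\begin{proof}
Let $\mathbf v$ have the coordinates $(w_i : w_0)$. If $\mathbf v \neq \xi$, take $j$ and $n$ from Lemma \ref{le:cover}. Then $M^{-n} Q_j(M)(w_1, w_2, w_3)$ satisfies the inequalities defining $\mathcal H$. So the triple of the $j$-th copy is positive and has no coloring, contrary to Lemma \ref{le:coloring}(1). Hence $\mathbf v = \xi$.

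Define $w_{k+3} = w_k - w_{k+1} - w_{k+2}$ for all $k \geqslant 0$. Then $(w_k : w_0) = \alpha^k$. Put
$$\pi_k = w_k - w_{k+1} = w_{k+2} + w_{k+3} = w_{k+1} - w_{k+4}.$$
The coloring $W$ of Lemma \ref{le:coloring} restricts to a coloring of each $(w_{k+1}, w_{k+2}, w_{k+3})$. Thus
\begin{equation}
W(t) = W(t - \pi_k) \qquad (\pi_k \leqslant t < w_k). \tag{$P_k$}
\end{equation}

Consider all ratios $(y : w_{k+3})$ with $k \geqslant 0$, $0 \leqslant y < w_{k+3}$ and $W(w_{k+1} + y) \neq W(w_{k+2} + y)$. It suffices to show that the set of these ratios satisfies \eqref{eq:C}. After shifting indices we may take $k = 0$.

Call $y' \in [-w_5, w_3)$ {\em split} if $W(w_4 + y') \neq W(w_5 + y')$. By $(P_0)$ and $(P_1)$, the element $y$ is split. By $(P_4)$, no negative element is split. If $w_6 \leqslant y < \pi_3$, then $y - \pi_3$ is split by $(P_3)$, which is impossible. If $y \geqslant w_4$, then $y - \pi_2$ is split by $(P_2)$, and so $y \geqslant \pi_2$. Three cases remain:
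$$0 \leqslant y < w_6; \qquad \pi_3 \leqslant y < w_4; \qquad y = \pi_2 + y' \ \text{ with $y' \in [0, w_6)$ split}.$$
The ratios of $w_6, \pi_3, w_4, \pi_2$ to $w_3$ are $q, 1 - \alpha, \alpha, 1 - q$. So these cases give the three terms of \eqref{eq:C}.
\end{proof}

\begin{lemma}
\label{le:complete}
Let $(e_n)_{n \geqslant 0}$ be a sequence of zeros and ones which is not eventually constant. Then $\Theta'$ has a real solution with $z/w_3 = (1-q) \sum e_n q^n$.
\end{lemma}
\begin{proof}
Since $Q_j(M)\xi = Q_j(\beta)\xi$, it suffices to solve $\Theta$ with $(w_1, w_2, w_3) = \xi$; the other copies are then solved by rescaling. Put $w_k = \alpha^k$ and $\pi_k = w_k - w_{k+1}$. Put also
$$z_n = w_{3n+3} (1-q) \sum_{j \geqslant 0} e_{n+j} q^j \in (0, w_{3n+3}), \qquad z = z_0.$$
Apply Lemma \ref{le:GL} to $K = [0, w_0]$, with base point $0$. Let $p_i$ translate $[0, w_i]$ onto $[w_0 - w_i, w_0]$. Let $x_0, y_1, y_2$ be defined only at $0$, with the values $w_0$, $w_1 + z$, $w_2 + z$.

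Then $x_i \cdot 0 = w_i$, and all the equations not involving $c$ are clear. If $c(x_i^{-1}x_0, x_j^{-1}x_0) > 0$, then $x_j x_i^{-1} = p_j^{-1} p_i$ sends $w_i + \epsilon$ to $w_j + \epsilon$ for small $\epsilon > 0$. This is impossible, because the partial translation $p_i$ is not defined there. The same argument applies to $y_2 y_1^{-1}$.

It remains to prove freeness. Let $\Gamma$ be the graph on $K$ in which two points are adjacent if they differ by one of the three numbers $w_0 - w_i$. We must show that $\Gamma$ is a forest, and that $0, w_0, w_1 + z, w_2 + z$ lie in distinct components. The neighbors of $w_0$ are $w_1, w_2, w_3$, and any cycle can be translated until its largest vertex is $w_0$. So it is enough to show that the six points
\begin{equation}
\label{eq:six}
0 < w_3 < w_2 < w_2 + z < w_1 < w_1 + z
\end{equation}
lie in distinct components of $\Gamma \smallsetminus \{w_0\}$.

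Let $\psi_k : [0, w_k) \to [0, w_{k+1})$ subtract $\pi_k$ from the points $t \geqslant \pi_k$ and fix the others. Apply $\psi_0, \psi_1, \ldots$ in turn. We claim that the ends $t < t' < w_0$ of an edge are eventually identified.

Suppose that before step $k$ their images differ by $w_k - w_{k+i}$, where $i \in \{1,2,3\}$. Then $\psi_k$ moves the larger image. If $i > 1$, the smaller one is less than $w_{k+i} < \pi_k$ and stays fixed, so the difference becomes $w_{k+1} - w_{k+i}$. If $i = 1$, then either the images merge, or the difference remains $\pi_k = w_{k+1} - w_{k+4}$. So, if they never merge, the larger image is moved at every step. It then equals $w_k - (w_0 - t')$ before step $k$, which is negative for large $k$. This proves the claim.

On the other hand, $\psi_2 \psi_1 \psi_0$ fixes $0$ and sends $w_i$ to $w_{i+3}$ for $i = 1,2,3$. The map $\psi_1 \psi_0$ sends $w_1 + z, w_2 + z$ to $w_4 + z, w_5 + z$. Since $z = e_0 \pi_2 + z_1$ and $0 < z_1 < w_6$, the map $\psi_2$ sends these to $w_4 + z_1, w_5 + z_1$. Thus after three steps we recover the configuration \eqref{eq:six}, with all indices increased by $3$ and $z_1$ in place of $z$. By induction no two of the six points are ever identified.
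\end{proof}

\begin{lemma}
\label{le:mult}
The set $D$ is representable. If $P \subset \R^k$ is representable and $f$ is a polynomial over $\Q(\beta)$, then $\{p \in P \mid f(p) = 0\}$ is representable.
\end{lemma}
\begin{proof}
By Lemmas \ref{le:sound} and \ref{le:complete}, the point $(\beta, \beta^2)$ is representable. Hence so is every element of $\Q(\beta)$.

Next we represent the set $E = (1-q)(D + \frac{q}{1-\theta}) \subset [0, 0.99]$. It consists of the numbers $(1-q)\sum e_n q^n$ whose digits $e_n \in \{0,1\}$ have the pattern $*10\,{*10}\ldots$, where each $*$ is arbitrary. Put
$$(\Delta_0, \Delta_1, \Delta_2) = \frac{(q - q^2,\ 1 - q,\ q^2 - 1)}{1 + q + q^2} = (0.113\ldots,\ 0.707\ldots,\ -0.821\ldots).$$
Take two copies of $\Theta'$ with equal units, and denote their forms $z$ by $z$ and $z^*$. Using Lemma \ref{le:closure}, require that $\rho = (z : w_3)$ lie in $[0, 0.99]$. Equate $z - z^*$ with the rational combination of $w_1, w_2, w_3$ whose ratio to $w_3$ is $\Delta_0$. The output is $z$.

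In any solution, $\rho$ and $\rho^* = (z^* : w_3)$ lie in $C$, and $\rho - \rho^* = \Delta_0$. The interval $J$ has length $0.087\ldots$, and its distance from $I_0 = [0,q]$ and from $I_1 = [1-q, 1]$ is $0.295\ldots$. So $\rho$ and $\rho^*$ lie in the same $I_e$. Removing the first digit $e$, that is, applying $t \mapsto (t - e(1-q))/q$, gives two points of $C$ with difference $\Delta_1$.

Since $\Delta_1 > \alpha$, these points lie in $I_1$ and $I_0$ respectively. Removing their first digits gives two points of $C$ with difference $\Delta_2 < -\alpha$, which lie in $I_0$ and $I_1$ respectively. One more removal restores the difference $\Delta_0$. By induction $\rho \in E$. Conversely, if $\rho \in E$, then $\rho - \Delta_0$ has the digit pattern $*01\,{*01}\ldots$, and Lemma \ref{le:complete} applies to both numbers. So $E$ is representable.

Now consider the representable conditions
$$s \in [1,2], \qquad x \in E, \qquad y \in sE, \qquad x + y \in (1+s)E.$$
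We claim that they force $y = sx$. Otherwise two distinct points of $E$ would have a convex combination in $E$ with weights in $[\frac13, \frac23]$, and the same would hold for $D$. The combination shares the common initial digits of the two points. After removing these digits it lies in $[\frac13, \frac23 + \eta]$, where $\eta = \theta/(1-\theta)$. But $D \subset [0, \eta] \cup [1, 1 + \eta]$, a contradiction. So $\{(s, x, sx) \mid s \in [1,2],\ x \in E\}$ is representable.

The greedy expansion in base $1/\theta$ shows that
\begin{equation}
\label{eq:sum}
[0,1] \subset D + \cdots + D \qquad (240 \text{ summands}).
\end{equation}
By distributivity, the graph of multiplication over some non-degenerate rational rectangle is representable. Affine changes of variables give the same for all rational rectangles. Together with the constants, this gives the second assertion. The first follows, since $D$ is an affine image of $E$ over $\Q(\beta)$.
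\end{proof}

\subsection{Auxiliary result}

We now show that all effectively closed compact sets are representable. For $A \subseteq \N = \{0, 1, \ldots\}$ put $[A] = \sum_{n \in A} \theta^n \in D$. A family of tuples of subsets of $\N$ is called representable if the corresponding set of tuples of numbers is. An operation on sets is called representable if its graph is.

We use the following estimate. If $c_n$ are integers with $|c_n| \leqslant 5$, and $c_m$ is the first non-zero one, then
\begin{equation}
\label{eq:digit}
\Big| \sum c_n \theta^n \Big| > \theta^m/2.
\end{equation}
Hence $[A] + [B] = [U] + 2[V]$ holds if and only if $U = A \mathbin{\triangle} B$ and $V = A \cap B$. Also $[\N] = 1/(1-\theta)$ and $[A + 1] = \theta [A]$. So Boolean operations, inclusion, shifts, and individual finite sets are representable.

Put $Z_i = \N \cap [2^i, 2^{i+1})$. All congruences below are modulo $12$. For a residue $r$ put
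$$S_r = \{2^i \mid i \equiv r\}, \qquad \Omega_r = \bigcup_{i \equiv r,\ i \geqslant 5} Z_i, \qquad \Omega_r^+ = \bigcup_{i \equiv r,\ i \geqslant 5} (Z_{i-1} \cup Z_i \cup Z_{i+1} \cup Z_{i+2}).$$

\begin{lemma}
\label{le:zones}
Each of the sets $S_r$, $\Omega_r$, $\Omega_r^+$, regarded as a one-element family, is representable.
\end{lemma}
\begin{proof}
Put $V_r = \{2^i + 2^j \mid i < j,\ i \equiv j \equiv r\}$. Then no $S_r$ contains $0$, and
$$[S_r]^2 = [S_{r+1}] + 2[V_r] \quad (0 \leqslant r \leqslant 10), \qquad [S_{11}]^2 = [S_0] - \theta + 2[V_{11}].$$
These conditions have no other solution in subsets of $\N$. Indeed, let $m$ be the least number at which two solutions differ. Their left-hand sides differ by at most $4\theta \cdot 2\theta^m$. By \eqref{eq:digit}, one of the right-hand sides differs by more than $\theta^m/2$, a contradiction.

Finally, $[\bigcup_{i \equiv r} Z_i] = ([S_r] - [S_{r+1} \smallsetminus \{1\}])/(1-\theta)$. The remaining sets are obtained from these unions and finite sets by Boolean operations.
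\end{proof}

Define the {\em copying operation}
$$\kappa_s(A) = \{2^i + a \mid i \equiv s,\ a \in A,\ a < 2^i\}.$$
It writes the first $2^i$ digits of $A$ in $Z_i$, for every $i \equiv s$. In particular, it is injective.

\begin{lemma}
\label{le:copy}
If $s - r$ is congruent to one of $4, \ldots, 8$, then the restriction of $\kappa_s$ to subsets of $\Omega_r$ is representable.
\end{lemma}
\begin{proof}
Let $A \subseteq \Omega_r$ and $B \subseteq \Omega_s$. We show that $B = \kappa_s(A)$ if and only if
\begin{equation}
\label{eq:copy}
[A]\,[S_s] = [B] + \sum_{\nu = 1}^{400} ([U_\nu] - [U'_\nu]) \quad \text{for some } U_\nu, U'_\nu \subseteq \Omega_r^+.
\end{equation}

Expanding the product gives $[A][S_s] = [\kappa_s(A)] + \sum_j R_j$. Here $j \equiv r$, $j \geqslant 5$, and $R_j$ is the sum of $\theta^{a + 2^i}$ over $a \in A \cap Z_j$ and $i < j$ with $i \equiv s$. It is a polynomial in $\theta$ with coefficients in $[0,j]$ and exponents in $[2^j, 2^{j+2})$.

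The minimal polynomial of $\theta = \beta^{-9}$ gives
$$241 = \theta^{-1} + 23\theta - \theta^2.$$
Write each coefficient of $R_j$ as $241c' + c''$ with $|c''| \leqslant 120$, and substitute this identity for $241$. If the coefficients were bounded in absolute value by $N \geqslant 400$, they are now bounded by $120 + 25(N + 120)/241 \leqslant N/2$. The range of exponents grows by at most $1$ on the left and $2$ on the right. After at most $j$ rounds the coefficients are bounded by $400$, and the exponents lie in $[2^{j-1}, 2^{j+3})$. So $B = \kappa_s(A)$ satisfies \eqref{eq:copy}.

For uniqueness, subtract two solutions of \eqref{eq:copy} with the same $A$. We get $\sum c_n \theta^n = 0$ with integers $|c_n| \leqslant 800$. Let $i \equiv s$, $i \geqslant 5$, and $b = i \pm 1$. The set $Z_b$ meets neither $\Omega_s$ nor $\Omega_r^+$, so $c_n = 0$ on $Z_b$. Therefore the algebraic integer
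$$\gamma = \sum_{n < 2^b} c_n \theta^{n - 2^b} \in \Z[\beta]$$
satisfies $|\gamma| \leqslant 1600\,\theta^{2^b} \leqslant 1600\,\theta^{16}$. Its other two conjugates have modulus at most $800$, because $|\omega|^9 < \frac12$. Its norm is thus less than $1$ in absolute value, and $\gamma = 0$.

Using both values of $b$ we obtain $\sum_{n \in Z_i} c_n \theta^n = 0$. On $Z_i$ the coefficients come only from the two sets $B$. By \eqref{eq:digit} these sets agree on $Z_i$.
\end{proof}

A family $\mathcal P \subseteq (2^\N)^k$ is {\em effectively closed} if its complement is the union of a recursively enumerable family of cylinders. By compactness, the image of such a family under a computable map is effectively closed, uniformly in the data.

\begin{lemma}
\label{le:classes}
Every effectively closed family $\mathcal P \subseteq (2^\N)^k$ is representable.
\end{lemma}
\begin{proof}
Shift each coordinate by $32$ and split it into its intersections with the twelve sets $\Omega_r$. Move each part into $\Omega_0$ by at most two copying operations from Lemma \ref{le:copy}. This defines an injective, computable and representable map on tuples, and it suffices to represent the image of $\mathcal P$. So we may restrict attention to tuples $A$ of subsets of $\Omega_0$. We view $A$ as an infinite word over $\{0,1\}^k$, and write $A|m$ for its prefix of length $m$.

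Consider a Turing machine which is confined to the cells occupied by its input. It enumerates the cylinders forming the complement of $\mathcal P$ and compares their defining words with the input. It prints $\bot$ if one of them is a prefix of the input, and it stops if it runs out of space. If $A \in \mathcal P$, it prints $\bot$ on no prefix of $A$. If $A \notin \mathcal P$, it prints $\bot$ on all sufficiently long prefixes.

Simulate this machine by a cellular automaton $\Phi$ of radius one on a finite alphabet $\mathcal A \cup \{\#\}$, where $\mathcal A \supset \{0,1\}^k$. The symbol $\#$ is a wall which is never created or erased. The {\em blocks}, that is, the maximal intervals without $\#$, evolve independently. On a block of input letters, the first step creates the head at the left wall.

Encode a configuration $\N \to \mathcal A \cup \{\#\}$ by the preimages of the letters of $\mathcal A$, and call their union its support. Unions and copying operations are applied to these preimages. The map $\Phi$ is built from shifts and Boolean operations, so it is representable.

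Let $I$ be the configuration which carries $A|2^i$ on each $Z_i \subset \Omega_4$ and is $\#$ elsewhere. It is obtained from $\kappa_4(A)$ and $\Omega_4$ by Boolean operations. For a configuration $Y$ supported in $\Omega_8$, consider the equation
$$Y = \Phi\big( \kappa_8(I) \cup \kappa_8(\kappa_0(Y)) \big).$$
It is representable by Lemma \ref{le:copy}. It determines $Y$ on $Z_i$ from the values of $I$ and $Y$ below $2^i$, so it has exactly one solution.

The supports of $I$ and $\kappa_0(Y)$ lie in $\Omega_4$ and $\Omega_0$, which are disjoint and not adjacent. The copying operations in the equation reproduce all blocks whole and keep them separated by walls. By induction, the words carried by the blocks of $Y$ are exactly the words $\Phi^t(A|2^i)$ with $t \geqslant 1$ and $Z_i \subset \Omega_4$. Hence $A \in \mathcal P$ if and only if the equation has a solution in which $\bot$ does not occur.
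\end{proof}

\begin{prop}
\label{pr:main}
Every compact effectively closed set $P \subset \R^k$ is representable. A system representing it can be computed from a rational box containing $P$ and an algorithm enumerating its complement.
\end{prop}
\begin{proof}
After an affine change we have $P \subseteq [0,1]^k$. Let $\sigma : (2^\N)^{240k} \to \R^k$ add the numbers $[A]$ in groups of $240$. This map is computable, so $\sigma^{-1}(P)$ is effectively closed, and it is representable by Lemma \ref{le:classes}. By \eqref{eq:sum} we have $P = \sigma(\sigma^{-1}(P))$, so $P$ is representable. All the constructions are effective, given the fixed polynomials of Lemma \ref{le:cover}.
\end{proof}

\subsection{Proof of the main theorem}

It remains to express a length system by conjugacy relations.

\begin{theorem}
\label{th:main}
Let $P \subset (0,\infty)^k$ be compact and effectively closed. There are a finitely generated free group $F$, a word-hyperbolic HNN extension
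$$G = \langle F, t_1, \ldots, t_n \mid t_i v_i t_i^{-1} = u_i,\ i \in [1,n] \rangle,$$
and non-trivial elements $g_0, \ldots, g_k \in F$ with the following properties.
\begin{enumerate}
\item[(a)] If $\phi$ is a homomorphism from $G$ to a group acting freely on a $\Lambda$-tree and $\phi(g_0) \neq 1$, then the ratio vector of $\phi(g_0), \ldots, \phi(g_k)$ lies in $P$.
\item[(b)] Every point of $P$ is the ratio vector of $g_0, \ldots, g_k$ for a free action of $G$ on an $\R^2$-tree.
\end{enumerate}
The presentation and the elements can be computed from a rational box containing $P$ and an algorithm enumerating the complement of $P$.

Conversely, for any finitely presented group and any non-trivial elements $g_0, \ldots, g_k$ of it, the finite ratio vectors of its free actions form an effectively closed set.
\end{theorem}
\begin{proof}
{\em The group.} Take a system representing $P$, with unit $\lambda_0$ and outputs $\lambda_1, \ldots, \lambda_k$. Add new letters $g_0, \ldots, g_k$ and the equations $l(g_i) = \lambda_i$ and $l(g_i^2) = 2l(g_i)$. Call the result $\Sigma$, and its alphabet $X$. In every solution of $\Sigma$ we have $\|g_i\| = \lambda_i$. Since $P \subset (0,\infty)^k$, real solutions of the original system extend to $\Sigma$ by a free product.

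Clear denominators, move negative terms to the other side, and add $l(g_0)$ to both sides. Each equation of $\Sigma$ then takes the form
\begin{equation}
\label{eq:linear}
l(f_1) + \cdots + l(f_r) = l(h_1) + \cdots + l(h_s),
\end{equation}
where $r, s \geqslant 1$ and the words are non-trivial. Discard it if the two lists of words are identical. Let $F = F(X) * F(a,b)$, and take the following pairs $(u_i, v_i)$:
\begin{enumerate}
\item[(i)] $(a, b)$, $(ab, ab^{-1})$ and $(a^3b^2, a^2bab)$;
\item[(ii)] $(a^m g_0^2, a^{m+1} g_0)$;
\item[(iii)] $(a^m f, a^{-m} f)$ and $(a^m f, b^m f)$, for each word $f$ in the equations \eqref{eq:linear};
\item[(iv)] $(a^{m+s} f_1 a f_2 \cdots a f_r,\ a^{m+r} h_1 a h_2 \cdots a h_s)$, for each equation \eqref{eq:linear}.
\end{enumerate}
The exponent $m \geqslant 10$ is chosen anew for each pair. We choose it so that words from different pairs of (ii)--(iv) contain different numbers of letters from $\{a^{\pm 1}, b^{\pm 1}\}$.

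Each word in (ii)--(iv) is cyclically reduced and has a unique longest syllable in $F(a,b)$. So it is not a proper power, and comparing syllables shows that it is not conjugate to its partner or to the inverse of its partner. The six words in (i) are checked directly. Thus the pairs satisfy the hypothesis of Lemma \ref{le:HNN}, and $G$ is word-hyperbolic.

\smallskip

{\em Proof of} (b). Take a real solution of $\Sigma$ with the given value. Extend it to $F$ by a free product, with $l(a^j) = l(b^j) = |j|\lambda_0$. By \eqref{eq:reduced}, the two words in each pair have the same translation length. Now apply Lemma \ref{le:HNN}.

\smallskip

{\em Proof of} (a). We omit $\phi$ from the notation. The two words in each pair are conjugate, so they have equal translation lengths. If $a = 1$, then (ii) gives $\|g_0^2\| = \|g_0\|$, and $g_0 = 1$. Hence $\|a\| = \|b\| > 0$.

Choose a base point $o \in A_a$ nearest to $A_b$, and let $d_0 = d(o, A_b)$. If $d_0 > 0$, then \eqref{eq:reduced} gives $\|a^3b^2\| = 5\|a\| + 2d_0$ and $\|a^2bab\| = 5\|a\| + 4d_0$, contrary to (i). So $o$ lies on both axes.

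If $\tau(a) = \tau(b)$ or $\tau(a^{-1}) = \tau(b^{-1})$, then $\tau(a^{-1}) \neq \tau(b)$ and $\tau(b^{-1}) \neq \tau(a)$. By \eqref{eq:reduced} we get $\|ab\| = 2\|a\| \neq \|ab^{-1}\|$, again contrary to (i). The same argument applies with $b^{-1}$ in place of $b$. So the four germs $\tau(a^{\pm 1}), \tau(b^{\pm 1})$ are distinct.

Let $f$ be a word from (iii) with non-trivial image. Call $x \in \{a, a^{-1}, b\}$ {\em good} for $f$ if $\tau(x^{-1}) \neq \tau(f)$ and $\tau(f^{-1}) \neq \tau(x)$. Each of these conditions fails for at most one $x$, so some $x$ is good. By \eqref{eq:reduced}, for any $m > 0$ the element $x$ is good if and only if $\|x^m f\| = m\|a\| + l(f)$. The pairs (iii) therefore show that $a$ is good for $f$.

Apply \eqref{eq:reduced} to a pair (iv), omitting the factors with trivial image. The two translation lengths are the two sides of \eqref{eq:linear}, each increased by $(m + r + s - 1)\|a\|$. So all the equations of $\Sigma$ hold at $o$, and $\lambda_0 = l(g_0) > 0$. Thus $\phi$ gives a solution of $\Sigma$. Its value is the ratio vector, which therefore lies in $P$.

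\smallskip

{\em The converse.} If the group is not tree-free, the set in question is empty. Otherwise we use the theorem that finitely presented tree-free groups have decidable word problem \cite{KMS}. Consider the theory of divisible ordered abelian groups with a constant $l(g)$ for each group element, together with the axioms of a free length function. This theory is recursively axiomatized.

Call a rational box $\prod (r_i, s_i)$ {\em excluded} if the inequalities $r_i\|g_0\| < \|g_i\| < s_i\|g_0\|$ are inconsistent with the theory. The excluded boxes are recursively enumerable, and they contain no ratio vector. By the compactness theorem, a point lying in no excluded box is a ratio vector.
\end{proof}

\begin{corollary}
\label{co:list}
No algorithm enumerates finite presentations of exactly the finitely presented tree-free groups, up to isomorphism.
\end{corollary}
\begin{proof}
Let $P_e$ be empty if the $e$-th Turing machine halts, and let $P_e = \{1\}$ otherwise. These sets are effectively closed, uniformly in $e$. Theorem \ref{th:main} gives a computable sequence of hyperbolic groups $G_e$, and $G_e$ is tree-free if and only if the machine does not halt. Isomorphism of finite presentations is recursively enumerable. So a list as in the statement would make the set of non-halting machines recursively enumerable.
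\end{proof}

\begin{corollary}
\label{co:theory}
The set of quasi-identities true in all tree-free groups is undecidable. Hence so is their universal theory. The same holds for groups acting freely on $\R^2$-trees.
\end{corollary}
\begin{proof}
Consider the quasi-identity saying that the defining relations of $G_e$ imply $g_0 = 1$. If the machine halts, it holds in all tree-free groups by (a). Otherwise it fails in $G_e$, which acts freely on an $\R^2$-tree by (b).
\end{proof}

\begin{corollary}
\label{co:noncomputable}
There is a word-hyperbolic group which acts freely on an $\R^2$-tree, and for which the relation $\|g\| \leqslant \|h\|$ is undecidable in every free action on a $\Lambda$-tree. In particular, it has no computable free length function in a computable ordered abelian group.
\end{corollary}
\begin{proof}
Fix two disjoint recursively enumerable sets which are recursively inseparable. Let $P$ consist of the numbers $1 + [A]$, where $A$ separates them. Then $P$ is non-empty, compact and effectively closed, and it contains no computable number. Let $G$ be the group given by Theorem \ref{th:main}. An algorithm comparing translation lengths would compare $\|g_1^m\|$ with $\|g_0^n\|$ for all $m, n$. It would thus compute the number $(\|g_1\| : \|g_0\|) \in P$.
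\end{proof}

These results carry over to the $\delta$-hyperbolic length functions of \cite{GKMS, GMS} for which $l(g^2) - l(g) > n\delta$ for all $g \neq 1$ and $n \in \N$. Indeed, factoring out the convex subgroup generated by $\delta$ turns such a function into a free length function with the same ratios.

\begin{thebibliography}{99}

\bibitem{AB} R. Alperin, H. Bass, {\em Length functions of group actions on $\Lambda$-trees}, Ann. of Math. Stud. 111 (1987), 265--378.

\bibitem{AR} P. Arnoux, G. Rauzy, {\em Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$}, Bull. Soc. Math. France 119 (1991), 199--215.

\bibitem{AS} P. Arnoux, \v{S}. Starosta, {\em The Rauzy gasket}, in: Further developments in fractals and related fields, Birkh\"auser, 2013, 1--23.

\bibitem{Bass} H. Bass, {\em Group actions on non-Archimedean trees}, in: Arboreal group theory, Springer, 1991, 69--131.

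\bibitem{BMS} G. Baumslag, A. Myasnikov, V. Shpilrain, {\em Open problems in combinatorial group theory}, online edition, \url{https://shpilrain.ccny.cuny.edu/gworld/problems/probact.html}.

\bibitem{BF} M. Bestvina, M. Feighn, {\em A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992), 85--101.

\bibitem{CMR} M. G. Castelli, F. Mignosi, A. Restivo, {\em Fine and Wilf's theorem for three periods and a generalization of Sturmian words}, Theoret. Comput. Sci. 218 (1999), 83--94.

\bibitem{Ch} I. Chiswell, {\em Introduction to $\Lambda$-trees}, World Scientific, 2001.

\bibitem{FPS} C. Frougny, E. Pelantov\'a, M. Svobodov\'a, {\em Parallel addition in non-standard numeration systems}, Theoret. Comput. Sci. 412 (2011), 5714--5727.

\bibitem{GL} D. Gaboriau, G. Levitt, {\em The rank of actions on $\R$-trees}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 549--570.

\bibitem{GLP} D. Gaboriau, G. Levitt, F. Paulin, {\em Pseudogroups of isometries of $\R$ and Rips' theorem on free actions on $\R$-trees}, Israel J. Math. 87 (1994), 403--428.

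\bibitem{Gam} S. Gambhir, {\em Satisfiability of word equations with length constraints is undecidable}, arXiv:2612.13897.

\bibitem{Ga} A. Garsia, {\em Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. 102 (1962), 409--432.

\bibitem{GKMS} A.-P. Grecianu, A. Kvaschuk, A. Myasnikov, D. Serbin, {\em Groups acting on hyperbolic $\Lambda$-metric spaces}, arXiv:1310.4882.

\bibitem{GMS} A.-P. Grecianu, A. Myasnikov, D. Serbin, {\em Hierarchy for groups acting on hyperbolic $\Z^n$-spaces}, arXiv:1611.00314.

\bibitem{GW} D. Groves, H. Wilton, {\em Enumerating limit groups}, Groups Geom. Dyn. 3 (2009), 389--399.

\bibitem{Gu} V. Guirardel, {\em Limit groups and groups acting freely on $\R^n$-trees}, Geom. Topol. 8 (2004), 1427--1470.

\bibitem{JM} J. P. Jones, Y. Matiyasevich, {\em Register machine proof of the theorem on exponential Diophantine representation of enumerable sets}, J. Symbolic Logic 49 (1984), 818--829.

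\bibitem{KMRS} O. Kharlampovich, A. Myasnikov, V. Remeslennikov, D. Serbin, {\em Groups with free regular length functions in $\Z^n$}, Trans. Amer. Math. Soc. 364 (2012); arXiv:0907.2356.

\bibitem{KMS} O. Kharlampovich, A. Myasnikov, D. Serbin, {\em Actions, length functions, and non-Archimedean words}, Internat. J. Algebra Comput. 23 (2013); arXiv:1211.3207.

\bibitem{Le} G. Levitt, {\em La dynamique des pseudogroupes de rotations}, Invent. Math. 113 (1993), 633--670.

\bibitem{Ly} R. Lyndon, {\em Length functions in groups}, Math. Scand. 12 (1963), 209--234.

\bibitem{MS} J. Morgan, P. Shalen, {\em Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984), 401--476.

\bibitem{Ra} G. Rauzy, {\em Nombres alg\'ebriques et substitutions}, Bull. Soc. Math. France 110 (1982), 147--178.

\bibitem{WELC} {\em Undecidability of word equations with length constraints via a ternary Euclidean algorithm}, preprint, arXiv:2612.41401.

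\end{thebibliography}

\end{document}
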